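\documentclass[11pt,a4paper]{article}
\usepackage[margin=0.92in]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newcommand{\A}{\mathcal A}
\newcommand{\F}{\mathbf F_\Phi}
\newcommand{\C}{\mathcal C(M)}
\newcommand{\HH}{\mathbf H}
\newcommand{\Z}{\mathbb Z_2}
\newcommand{\eps}{\varepsilon}
\newcommand{\Vol}{\operatorname{Vol}}
\newcommand{\spt}{\operatorname{spt}}
\title{Morse Theory for Surfaces with Prescribed Anisotropic Mean Curvature}
\author{Claude}
\date{Autonomous unpublished manuscript}
\begin{document}
\maketitle

\begin{abstract}
Let $(M^3,g)$ be a closed Riemannian manifold and let $\Phi$ be a smooth even elliptic integrand with the stable Bernstein property, for example one with ellipticity ratio less than $16$. For generic $h$, we prove strong Morse inequalities for $\A_{\Phi,h}(E)=\F(E)-\int_Eh$, counting only smooth embedded critical boundaries of multiplicity one. The same holds for $h=0$ when $\Phi$ is bumpy. As a consequence, the anisotropic $p$-width is attained, for every $p$, by a two-sided embedded surface of multiplicity one and Morse index exactly $p$. The proof computes the local homology of the functional and uses no mass-ratio bounds.
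\end{abstract}

\section{Introduction}

Let $(M^3,g)$ be a closed connected Riemannian manifold, $\Phi$ a smooth even elliptic integrand, and $h\in C^\infty(M)$. On Caccioppoli sets we consider
\[
\A(E)=\A_{\Phi,h}(E)=\F(E)-\int_Eh\,dV_g,\qquad \F(E)=\int_{\partial^*E}\Phi(y,\nu_E)\,d\mathcal H^2 .
\]
A smooth critical boundary has anisotropic mean curvature $H_\Phi=h$. It is called an $h$-APMC boundary, or $\Phi$-minimal if $h=0$. A Morse theory for $\A$ should bound from below the number of such boundaries of each index, in terms of the topology of the sublevel sets.

For the area functional, this program was proposed by Marques and Neves \cite{MN16} on the basis of Almgren--Pitts theory \cite{Pit81}. Its main obstacle is that min--max surfaces can have multiplicity. Generic multiplicity one was proved by Chodosh and Mantoulidis \cite{CM20} in dimension three, and by Zhou \cite{Zho20} using the prescribed mean curvature theory of Zhou and Zhu \cite{ZZ20}. The exact index was then determined in \cite{MN21}, and the Morse inequalities were proved in \cite{MMN23}.

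Anisotropic energies have no monotonicity formula. De Philippis and De Rosa \cite{DD24} obtained min--max surfaces with at most one singular point. De Philippis, De Rosa and Li \cite{DDL24} removed that point using nested sweepouts with bounded mass ratios. Jiao and Zou extended this method to $\A_{\Phi,h}$ \cite{JZ26a}, and proved generic multiplicity one and index one for the first width \cite{JZ26b}. The higher widths $\omega_p(\Phi)$ satisfy a Weyl law \cite{DH26}, but nested sweepouts are not available for them. De Rosa, Halavati and Wang \cite{DHW26} proved removable singularity theorems under pinching assumptions on $\Phi$, and pointed to the multiplicity one and Morse index conjectures as the next step.

Here we prove these conjectures, together with the Morse inequalities, for the following class of integrands.

\begin{definition}\label{def:B}
$\Phi$ has the \emph{Bernstein property} if, for each $y\in M$, every complete, connected, two-sided, stable $\Phi(y,\cdot)$-minimal immersion in $T_yM$ without transversal self-intersections is a plane.
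\end{definition}

This property is unchanged when $\Phi$ is multiplied by a positive function on $M$. It holds whenever the ellipticity ratio of each $\Phi(y,\cdot)$ is less than $16$; see Section~\ref{ss:var}.

Let $c_k(b)$ be the number of sets $E$ with $\A(E)<b$ whose boundary is a smooth embedded $h$-APMC surface of Morse index $k$. The sets $\varnothing$ and $M$ are counted with index zero. The sublevel sets $\{\A\le t\}$ are compact in $L^1$, and we put
\[
\beta_k(b)=\dim\varinjlim_{t\uparrow b}\check H_k(\{\A\le t\};\Z).
\]
Call $\Phi$ \emph{bumpy} if every closed connected embedded $\Phi$-minimal surface is nondegenerate and, when it is one-sided, the first Jacobi eigenvalue of its two-sided double cover is nonzero. For any $\Phi$, the integrand $e^u\Phi$ is bumpy for a residual set of $u\in C^\infty(M)$.

\begin{theorem}[Morse inequalities]\label{thm:morse}
Let $\Phi$ have the Bernstein property. There is a residual set $\mathcal G_\Phi\subset C^\infty(M)$ such that the following holds. If $h\in\mathcal G_\Phi$, or if $h=0$ and $\Phi$ is bumpy, then all $c_k(b)$ and $\beta_k(b)$ are finite, and
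\[
\sum_{j=0}^k(-1)^{k-j}c_j(b)\ \ge\ \sum_{j=0}^k(-1)^{k-j}\beta_j(b)\qquad(k\ge0,\ b\in\mathbb R).
\]
For $h=0$ this also holds after identifying each set with its complement.
\end{theorem}

\begin{theorem}[Multiplicity one and exact index]\label{thm:index}
Let $\Phi$ be bumpy and have the Bernstein property. For every $p\ge1$ there is a smooth, closed, embedded, two-sided $\Phi$-minimal surface $\Sigma_p=\partial E_p$ with
\[
\F(E_p)=\omega_p(\Phi),\qquad \operatorname{index}(\Sigma_p)=p .
\]
\end{theorem}

To our knowledge, the case $h\in\mathcal G_\Phi$ of Theorem~\ref{thm:morse} is new even for the area integrand.

We have not removed the Bernstein hypothesis, so for an arbitrary integrand both theorems are conditional. It enters only through the curvature estimate of Lemma~\ref{lem:curv}. The estimates stated in \cite[Theorem~2.8]{DD24} and \cite[Theorem~4.9]{JZ26a} have constants that depend on the total area, and by rescaling they would give an area-free estimate for every $\Phi$. We can justify them only when the area is bounded by a multiple of the squared distance to the boundary, so we do not use them.

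The proof attaches local homology groups to each pair consisting of a set and a limiting energy measure, in the spirit of Morse's functional topology \cite{Mor37}. By a form of Pitts' combinatorial argument, these groups vanish in low degrees unless the pair is almost minimizing in annuli. A penalization in a negative Sobolev norm shows that such a pair is a smooth limit of almost stable boundaries, so no replacements have to be glued. We remove the remaining singular points by using the distance between neighboring sheets as a cutoff function. This distance was used in \cite{DHW26}, following \cite{BK23}, under an extra assumption on $\Phi$ that our argument does not need. Finally, a perturbation adapted from Zhou \cite{Zho20} shows that pairs with multiplicity contribute no homology.

Section~\ref{s:pre} contains preliminaries. Section~\ref{s:cpt} treats removable singularities, compactness and genericity. Section~\ref{s:morse} develops the Morse theory and proves the main results. The appendix relates sublevel homology to sweepouts.

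\section{Geometric and variational preliminaries}\label{s:pre}

\subsection{Notation and terminology}

Let $\C$ be the space of Caccioppoli sets with distance $|E\triangle F|=\Vol(E\triangle F)$, and put $\mu_E=\Phi(y,\nu_E)\mathcal H^2\llcorner\partial^*E$. If $E_j\to E$ and $\mu_{E_j}\rightharpoonup\mu$, then $\mu\ge\mu_E$. Moreover,
\begin{equation}\label{eq:sub}
\F(E\cup F)+\F(E\cap F)\le\F(E)+\F(F).
\end{equation}

Homology has $\Z$ coefficients. For compact metric pairs, $H_k$ denotes \v Cech homology, which is exact over a field. For pairs of open subsets of a locally compact space, it denotes the direct limit over compact pairs. This theory has excision and Mayer--Vietoris sequences. For a compact pair in a Hilbert space, \v Cech homology is the inverse limit of the singular homology of its $\delta$-neighborhoods. We also use the Vietoris--Begle theorem: a continuous surjection of compact metric spaces with convex fibers induces isomorphisms in homology.

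\subsection{Second variation and curvature estimates}\label{ss:var}

By \emph{data} we mean a pair $(\Phi',h')$, where $\Phi'=(1+\psi)\Phi$ with $\|\psi\|_{C^8}\le\frac12$, and $h'$ lies in a fixed bounded subset of $C^8(M)$. Convergence of data is in $C^8$, and smooth convergence of surfaces means local $C^4$ convergence.

On a two-sided surface $S$ with $H_{\Phi'}=h'$, the second variation is
\[
Q(u)=\int_S\langle\Psi\nabla u,\nabla u\rangle-Vu^2,\qquad V=\operatorname{tr}(\Psi A^2)+O(1+|A|).
\]
Here $A$ is the second fundamental form and $\Psi$ is the vertical Hessian of $\Phi'$ restricted to $TS$; see \cite[Appendix~A]{DM17}. We call $S$ \emph{almost stable} in $U$ if $Q(u)\ge-\int u^2$ for every $u$ on $S$ with compact support over $U$. In that case
\begin{equation}\label{eq:stab}
\int_S|A|^2u^2\le C\int_S(|\nabla u|^2+u^2).
\end{equation}

For a constant integrand and $h=0$ we have $\operatorname{tr}(\Psi A)=0$. Hence $K\le0$, and the Cayley--Hamilton theorem gives $V=-K\operatorname{tr}\Psi$. Let $R$ be the ellipticity ratio, that is, the largest eigenvalue of $\Psi$ over all normals divided by the smallest. Stability implies $\int|\nabla u|^2+\frac2RKu^2\ge0$. By Kawai's theorem \cite{Kaw88}, a complete noncompact oriented surface with $K\le0$ satisfying this inequality with $2/R>1/8$ is flat. Thus $R<16$ implies the Bernstein property.

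From now on $\Phi$ has the Bernstein property.

\begin{lemma}\label{lem:curv}
Let $S$ be properly immersed and almost stable in $U$, with $H_{\Phi'}=h'$ and no transversal self-intersections. Then $|A|\le C/\min\{1,\operatorname{dist}(\cdot,\partial U)\}$, uniformly in the data.
\end{lemma}

\begin{proof}
Otherwise, point selection and rescaling give a complete immersion with $|A|=1$ at one point, minimal for a constant multiple of some $\Phi(y,\cdot)$. The term $\int u^2$ disappears under rescaling, so the limit is stable. It has no transversal self-intersections, contrary to Definition~\ref{def:B}.
\end{proof}

\subsection{Pairs and critical pairs}

Let $\mathbb H=H^{-12}(M)\times H^{-12}(M)$, and set
\[
X=\{(\mathbf 1_E,\mu):E\in\C,\ \mu\ge\mu_E\text{ a finite measure}\}\subset\mathbb H,\qquad \iota E=(\mathbf 1_E,\mu_E).
\]
We write points of $X$ as $(E,\mu)$. The energy $a(E,\mu)=\mu(M)-\int_Eh$ extends to a continuous linear functional on $\mathbb H$. We use three facts.
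\begin{itemize}
\item[(X1)] $X$ is closed, its bounded closed subsets are compact, and so is $X\cap\{a\le b\}$. Convergence in $X$ means $L^1$ convergence of sets and weak convergence of measures.
\item[(X2)] The fibers of $(E,\mu)\mapsto E$ are convex, and the condition $\mu\ge\mu_E$ is local on $M$.
\item[(X3)] $\iota(\C)$ is dense in $X$.
\end{itemize}
The first follows from BV compactness and lower semicontinuity, and the second is immediate. For the third, approximate $E$ strictly by smooth sets, and approximate $\mu-\mu_E$ by point masses off their boundaries. Then replace each point mass by many tiny balls, added to or removed from the set.

\begin{definition}
A pair $x=(E,\mu)$ is \emph{layered} in $U$ for $(\Phi',h')$ if each point of $U$ has a coordinate cylinder containing $C^4$ graphs $u_1\le\dots\le u_m$, $m\ge0$, with the following properties. The measure $\mu$ is the sum of their $\Phi$-energy measures. The $m+1$ regions they determine, some possibly empty, belong alternately to $E$ and to its complement. Each graph satisfies $H_{\Phi'}=h'$ for the normal pointing out of the adjacent region of $E$.
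\end{definition}

The graphs and their orientations are determined by $x$. Equally oriented sheets that touch coincide, by the strong maximum principle. Hence the distinct oriented sheets form a properly immersed two-sided surface $S_x$ without transversal self-intersections. We call $x$ almost stable in $U$ if $S_x$ is.

\begin{lemma}\label{lem:closed}
Suppose $x_j\to x$, where the $x_j$ are layered and almost stable in $U$ for convergent data. Then $x$ is layered and almost stable in $U$ for the limit data, and along a subsequence the sheets converge smoothly.
\end{lemma}

\begin{proof}
By Lemma~\ref{lem:curv} and the mass bound, each point has a fixed neighborhood containing a bounded number of ordered graphs with uniform estimates. Pass to the limit. A test function on a component of $S_x$ pulls back to the nearby sheets of $S_{x_j}$, which cover it finitely. So almost stability passes to the limit.
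\end{proof}

\begin{definition}
A pair is \emph{$p$-critical} if it is layered in $M$ and is almost stable in at least one of any $p+1$ open sets with disjoint closures.
\end{definition}

A smooth embedded critical boundary of index at most $p$ is $p$-critical.

\section{Removable singularities, compactness and genericity}\label{s:cpt}

\subsection{Removable singularities}

\begin{theorem}\label{thm:rem}
Let $x=(E,\mu)\in X$ be layered and almost stable in a punctured ball about $y$, with $\mu(\{y\})=0$. Then $x$ is layered in the whole ball.
\end{theorem}

\begin{proof}
Write $S=S_x$ and $r=\operatorname{dist}(\cdot,y)$. After shrinking the ball, Lemma~\ref{lem:curv} gives $|A|\le C/r$. The rest of the proof uses only this bound, finite area and \eqref{eq:stab}.

\medskip\noindent\textbf{Step 1: the gap function.}
Fix a small $\delta>0$. At a point of $S$, follow the positive normal geodesic until it meets another sheet whose normal makes an acute angle with it. Let $w>0$ be the minimum of this distance and $\delta r$.

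Sheets do not cross and $|A|\le C/r$. Hence every sheet within distance $2\delta r$ of the point is a normal graph of small slope over a disk of radius $\theta r$, where $\theta$ is independent of $\delta$. Equally oriented sheets are disjoint and solve the same equation. So $w$ is locally Lipschitz, and it is $C^2$ where $w<\delta r$. The Harnack inequality and gradient estimate give $|\nabla w|\le Cw/r$.

Each point of $M$ lies on at most two of the open normal segments of length $w$, one for each orientation. Comparing volumes, with $S_\rho=S\cap\{\rho<r<2\rho\}$, we obtain
\begin{equation}\label{eq:pack}
\int_{S_\rho}w\le C\rho^3,\qquad \mathcal H^2\bigl(S_\rho\cap\{w\ge\delta r/2\}\bigr)\le C_\delta\rho^2 .
\end{equation}

The energy density of a normal graph is a regular function of $(w,wA,\nabla w)$, with uniform bounds. Put $\vartheta=|\nabla w|+w(1+|A|)$, so that $\vartheta\le C\delta$. Expanding the Euler--Lagrange equation gives
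\begin{equation}\label{eq:gap}
\Bigl|\int\langle\Psi\nabla w,\nabla\varphi\rangle-Vw\varphi\Bigr|\le C\int\vartheta^2\bigl(|\nabla\varphi|+(1+|A|)|\varphi|\bigr)
\end{equation}
for Lipschitz $\varphi$ compactly supported in $\{w<\delta r\}$.

\medskip\noindent\textbf{Step 2: finite total curvature.}
For $\tau>0$ put
\[
v=\min\{1,(w/\tau)^{3/8}\},\qquad \beta(w)=\tau^{-3/4}(w^{-1/4}-\tau^{-1/4})_+ .
\]
On $\{w<\tau\}$, the quantity $-\beta'|\nabla w|^2$ is a positive constant multiple of $|\nabla v|^2$. On the same set,
\[
\beta w+|\beta'|w^2\le Cv^2,\qquad \beta|\nabla w|\le Cv|\nabla v|.
\]
Take $\varphi=\beta(w)\zeta^2$ in \eqref{eq:gap}. Use $V\ge-C$, $\vartheta\le C\delta$ and the Cauchy--Schwarz inequality. For small $\delta$ this yields
\begin{equation}\label{eq:cacc}
\int|\nabla v|^2\zeta^2\le C\int_{\{w<\tau\}}v^2(|\nabla\zeta|^2+\zeta^2)+C\delta\int|A|^2v^2\zeta^2,
\end{equation}
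with $C$ independent of $\delta$ and $\tau$.

Let $\zeta_0$ be a fixed cutoff equal to one near $y$. Let $\zeta_\rho$ be its product with a standard cutoff that vanishes for $r\le\rho$ and equals one for $r\ge2\rho$. Apply \eqref{eq:cacc} with $\zeta=\zeta_\rho\,\chi(w/\delta r)$, where $\chi=1$ on $[0,\frac12]$ and $\chi=0$ on $[\frac34,1]$.

Consider the terms involving $\nabla\chi$, and the part of $\int|\nabla v|^2\zeta_\rho^2$ where $\chi\ne1$. By \eqref{eq:pack}, they are bounded by
\[
C\int_{\{\delta r/2\le w<\tau\}}\frac{v^2}{r^2}\le C_\delta\sum_{2^{-i}\le2\tau/\delta}(2^{-i}/\tau)^{3/4}\le C_\delta .
\]
By H\"older's inequality, \eqref{eq:pack} and finite area, the cutoff at the puncture costs at most
\[
C\rho^{-2}\tau^{-3/4}\int_{S_\rho}w^{3/4}\le C\tau^{-3/4}\rho^{1/4}.
\]
Now \eqref{eq:stab} with $u=v\zeta_\rho$ gives
\[
\int|A|^2v^2\zeta_\rho^2\le C_\delta+C\tau^{-3/4}\rho^{1/4}+C\delta\int|A|^2v^2\zeta_\rho^2 .
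\]
Fix $\delta$ so that the last term is absorbed. Letting $\rho\to0$ and then $\tau\to0$ gives $\int|A|^2\zeta_0^2<\infty$.

\medskip\noindent\textbf{Step 3: removal.}
This step is classical; compare \cite{Whi87}. Interior estimates now give $|A|=o(1/r)$, so $r^2$ is strictly convex on $S$ near $y$. In a small ball, $S$ therefore consists of finitely many disks and finitely many annuli tending to $y$. At each small scale, an annulus is a multigraph of small slope. It is single-valued, because equally oriented sheets are disjoint.

On one such annulus, let $e(\rho)=\int_{r<\rho}|A|^2$, computed in a Euclidean chart. The equation gives $|A|^2\le C(1-\det A)$. The integral of $\det A$ over $\{r<\rho\}$ is small, so it equals the signed area enclosed by the short Gauss image of $\{r=\rho\}$. The isoperimetric inequality gives $e(\rho)\le C\rho e'(\rho)+C\rho^2$.

Thus $e(\rho)\le C\rho^{2\gamma}$ and $|A|\le Cr^{\gamma-1}$ for some $\gamma>0$. The annulus extends to a $C^{1,\gamma}$ graph that solves the equation weakly, and hence classically. The ordering of the sheets persists at $y$, and $\mu$ has no atom there.
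\end{proof}

\begin{lemma}\label{lem:crit}
Suppose that $\mu$ has no atoms, and that $x=(E,\mu)$ is layered and almost stable in at least one of any $p+1$ open sets with disjoint closures. Then $x$ is $p$-critical.
\end{lemma}

\begin{proof}
For each $y$ there is $\rho>0$ such that $x$ is layered and almost stable in every annulus $\{s<r<\rho\}$. Otherwise we could successively choose $p+1$ annuli with disjoint closures in which this fails. Apply Theorem~\ref{thm:rem}.
\end{proof}

\subsection{Compactness}

\begin{proposition}\label{prop:cpt}
Let $x_j=(E_j,\mu_j)\to x=(E,\mu)$, where the $x_j$ are $p$-critical for convergent data. Then $x$ is $p$-critical, and along a subsequence:
\begin{itemize}
\item[(i)] the sheets converge smoothly outside a finite set $Y$;
\item[(ii)] every neighborhood of $\spt\mu$ eventually contains $\spt\mu_j$;
\item[(iii)] the convergence is smooth near each point at which $x$ has a single sheet of multiplicity one.
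\end{itemize}
\end{proposition}

\begin{proof}
Testing the first variation with a cut-off radial field gives $\mu_j(B_\rho)\le C\mu_j(B_{2\rho}\setminus B_\rho)$ for small $\rho$. Iteration gives $\mu_j(B_\rho)\le C\rho^\gamma$ for some $\gamma>0$, so $\mu$ has no atoms. Given $p+1$ open sets with disjoint closures, a subsequence is almost stable in one of them. Lemmas~\ref{lem:closed} and~\ref{lem:crit} show that $x$ is $p$-critical.

Pass to a subsequence such that, in each ball of a countable base, almost stability either eventually holds or eventually fails. At most $p$ points lie in no ball of the first kind. This proves (i). If (ii) failed, closed surfaces of bounded anisotropic mean curvature would shrink to a point of $Y$. Comparison with small spheres excludes this.

For (iii), take a small cylinder over a disk $D$ centered at the point. Near its lateral boundary, $x_j$ is a single graph $u_j$. By the implicit function theorem, the equally oriented solutions on $D$ with boundary values $u_j+t$, $|t|<t_0$, foliate a fixed neighborhood of the limit disk; see \cite[Appendix]{Whi87}. By (ii), this neighborhood contains all of $\spt\mu_j$ in the cylinder.

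At a maximum of $t$ on $\spt\mu_j$, the top sheet is oriented like the leaves, since the region above it belongs to the same phase as the region above $u_j$. The strong maximum principle forces this maximum to be zero. The minimum is zero for the same reason. So $x_j$ is the leaf $t=0$, and it converges smoothly.
\end{proof}

\subsection{Generic prescription functions and bumpy integrands}

Let $\mathcal S(p,b)$ be the set of $p$-critical pairs for $(\Phi,h)$ with $a\le b$. It is compact by Proposition~\ref{prop:cpt}. A \emph{nondegenerate boundary} is a pair $\iota E$ such that $\partial E$ is a smooth embedded $h$-APMC surface, possibly empty, with no nonzero Jacobi field.

We use the Sard--Smale argument in the form of White \cite{Whi91}. If the linearized equation is surjective when the parameter is allowed to vary, then all solutions are nondegenerate for a residual set of smooth parameters. By the implicit function theorem and separability, nondegenerate solutions lie on countably many local branches depending smoothly on the parameter.

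\begin{proposition}\label{prop:genh}
There is a residual set $\mathcal G_\Phi\subset C^\infty(M)$ such that, for $h\in\mathcal G_\Phi$, every $\mathcal S(p,b)$ is finite and consists of nondegenerate boundaries.
\end{proposition}

\begin{proof}
By \cite[Proposition~3.3]{JZ26a}, there is an open dense set of $h$ for which $\{h=0\}$ is a regular surface whose anisotropic mean curvature has zero as a regular value. Take such an $h$ and a $p$-critical pair $x$.

Oppositely oriented sheets cannot agree on an open set, since that set would be a $\Phi$-minimal piece of $\{h=0\}$. Two coinciding sheets of equal orientation would enclose one of opposite orientation. Therefore all sheets have multiplicity one, and the immersion $S_x\to M$ is injective off a closed nowhere dense set.

A Jacobi field orthogonal to all variations of $h$ thus vanishes. So for residual $h$, all closed solutions that are injective off such a set are nondegenerate.

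Consider a branch of these solutions, and suppose that at some parameter two ordered sheets touch at $q_1,q_2$. Their normals are opposite. A variation $\dot h$ produces a normal variation $u$ with
\[
u(q_1)+u(q_2)=\int\bigl(G(q_1,\cdot)+G(q_2,\cdot)\bigr)\dot h,
\]
where $G$ is the Green function of the Jacobi operator. The sum of Green functions is not identically zero. Hence some $\dot h$ makes the gap between the sheets negative at the touching point, while it stays positive at a nearby point. This crossing is an open condition, and it is incompatible with being layered.

So on each branch, the parameters giving a layered surface with a touching point form a nowhere dense set. Remove these countably many sets. Every $p$-critical pair is now a nondegenerate boundary. It is isolated by Proposition~\ref{prop:cpt}(iii), and compactness gives finiteness.
\end{proof}

Bumpiness is generic for the same reasons. The normal derivative of $u$ changes $H_{e^u\Phi}$ arbitrarily along an embedded surface, which gives nondegeneracy for residual $u$. On a branch of one-sided surfaces $\Sigma$, add to $u$ a small multiple of $\operatorname{dist}^2(\cdot,\Sigma)$, cut off away from $\Sigma$. This keeps $\Sigma$ minimal and makes the first eigenvalue of its double cover nonzero.

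When $h=0$, a $p$-critical pair is supported on finitely many disjoint closed embedded $\Phi$-minimal surfaces, each with an integer multiplicity.

\begin{proposition}\label{prop:mult}
Let $h=0$ and let $\Phi$ be bumpy.
\begin{itemize}
\item[(i)] Every $\mathcal S(p,b)$ is finite.
\item[(ii)] Suppose $x\in\mathcal S(p,b)$ has a component of multiplicity at least two. Then there is $\sigma_x\in\{\pm1\}$ such that $x$ is not a limit of $p$-critical pairs for constant prescriptions $(\Phi,\sigma_x\eps_j)$ with $\eps_j\downarrow0$.
\end{itemize}
\end{proposition}

\begin{proof}
Let $x_j\to x$ be $p$-critical for $(\Phi,\kappa_j)$, with constants $\kappa_j\to0$. Fix a component $\Sigma$ of $x$, of multiplicity $m$. If $\Sigma$ is one-sided, lift everything to the double cover of a tubular neighborhood. We can then speak of the upward direction, and the first eigenvalue $\lambda_1$ is nonzero.

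Outside $Y$, the pair $x_j$ consists of graphs $u_1\le\dots\le u_m$. Since $\Phi$ is even, their upward mean curvatures are $H_i=(-1)^{i-1}H_1$, with $H_1=\pm\kappa_j$. The sign in $\pm\kappa_j$ depends only on the phase of $x$ below $\Sigma$. We make two observations.

\emph{(a) If $\lambda_1<0$, then for large $j$ there are no distinct graphs $u_i\le u_l$ with $H_l\ge H_i$.} Otherwise, on any fixed connected domain compactly contained in $\Sigma\setminus Y$, the difference $u_l-u_i$ is a positive supersolution of a symmetric linearized operator. The quadratic form of this operator is then nonnegative, and it converges to $Q$. Finite sets have zero capacity, so $\lambda_1\ge0$.

\emph{(b) If $\lambda_1>0$, a neighborhood of $\Sigma$ is foliated by surfaces $\Sigma^t$ of constant upward mean curvature $t$, and $H_1\le t\le H_m$ on the part of $x_j$ near $\Sigma$.} The foliation exists by the implicit function theorem, because the inverse of the stability operator preserves positivity. For the inequalities, compare the top sheet with the leaf at a maximum of $t$, and the bottom sheet with the leaf at a minimum.

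For (i), take $\kappa_j=0$. If $\lambda_1>0$, then (b) shows that $\spt\mu_j$ equals $\Sigma$ near $\Sigma$. If $\lambda_1<0$, then (a) shows that all the graphs coincide. The argument for Proposition~\ref{prop:cpt}(iii), in which orientation is now irrelevant, gives smooth convergence of the supports. Nondegeneracy again shows that $\spt\mu_j$ equals $\Sigma$ near $\Sigma$. Hence $x_j=x$ eventually, and the compact set $\mathcal S(p,b)$ is finite.

For (ii), choose $\Sigma$ with $m\ge2$. If $\lambda_1<0$, choose $\sigma_x$ so that $H_1=-\eps_j$. Then $H_2>H_1$, contradicting (a). If $\lambda_1>0$, choose it so that $H_1=\eps_j$. For even $m$, (b) gives $\eps_j\le-\eps_j$. For odd $m$, (b) forces every sheet to equal $\Sigma^{\eps_j}$, although $H_2=-\eps_j$.
\end{proof}

\section{Morse theory in dimension three}\label{s:morse}

Fix $p$ and an upper energy bound. All pairs below then have mass at most some fixed $\Lambda$. We work with
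\[
f=a+g,\qquad g\in C^2(\mathbb H),\qquad \|g\|_{C^2}\le\frac{\eta}{2p+2},
\]
where $\eta>0$ is small depending on $\Lambda,\Phi,h$. The derivative $Df(z)$ is represented by two functions in $H^{12}\subset C^8$. Therefore
\[
Df(z)[\iota F]=\A_{\Phi^z,h^z}(F)
\]
for data $(\Phi^z,h^z)$ depending continuously on $z$. We write $f(E)=f(\iota E)$ and $X^c=X\cap\{f<c\}$.

\subsection{Local homology}

For a compact set $Y\subset X\cap\{f=c\}$, let $\HH_k(Y)$ be the inverse system
\[
\{H_k(U,U\cap X^c)\}_U,
\]
indexed by the open neighborhoods $U$ of $Y$ in $X$. We regard it as a pro-vector space. Thus $\HH_k(Y)=0$ means that every $U$ contains a smaller neighborhood for which the induced map is zero.

A point $x$ is \emph{trivial} if $\HH_k(\{x\})=0$ for all $k\le p$. It is an \emph{$l$-cell} if $\HH_l(\{x\})\cong\Z$ and the other groups vanish.

\begin{proposition}\label{prop:alg}
Suppose all points of $X^b$ are trivial, apart from finitely many cells. Let $m_k(c)$ be the number of $k$-cells at level $c$. If $c<c'\le b$ and none of these cells has level in $(c,c')$, then
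\begin{equation}\label{eq:crit}
\dim H_k(X^{c'},X^c)=m_k(c)\qquad(k\le p-1).
\end{equation}
Consequently the strong Morse inequalities hold for $X^b$ in degrees at most $p-1$.
\end{proposition}

\begin{proof}
We first show, by induction on $k\le p$, that $\HH_k(Y)=0$ whenever all points of $Y$ are trivial. Fix a neighborhood $W$ of $Y$. Call a compact set $Y'\subset Y$ small if $\HH_k(Y')\to H_k(W,W\cap X^c)$ is zero. Every point has a small compact neighborhood in $Y$. By the exact sequence
\[
\HH_k(Y_1)\oplus\HH_k(Y_2)\to\HH_k(Y_1\cup Y_2)\to\HH_{k-1}(Y_1\cap Y_2)=0,
\]
a union of two small sets is small. Hence $Y$ is small.

Now let $Y=X\cap\{f=c\}$, with cells $x_i$. Mayer--Vietoris gives $\HH_k(Y)\cong\bigoplus_i\HH_k(Y\cap\overline B_\rho(x_i))$ for $k\le p$, compatibly for all small $\rho$. Letting $\rho\to0$ gives $\HH_k(Y)\cong\Z^{m_k(c)}$. By excision and (X1), $\HH_k(Y)$ is the system $\{H_k(X^{c+\eps},X^c)\}_{\eps>0}$.

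Next suppose all points with level in $[s,s')$ are trivial. We claim that $H_k(X^{s'},X^s)=0$ for $k\le p$. Given a class, let $t\in[s,s')$ be the infimum of the levels $t'\ge s$ such that it comes from $H_k(X^{t'},X^s)$. By the preceding paragraph it maps to zero in $H_k(X^{s'},X^t)$, so it comes from $H_k(X^t,X^s)$. Since supports are compact, $t=s$, and the class is zero.

The exact sequence of a triple now shows that $H_k(X^{c+\eps},X^c)$ is independent of $\eps\in(0,c'-c]$ for $k\le p-1$. This gives \eqref{eq:crit}. The Morse inequalities follow from the usual subadditivity of alternating sums of Betti numbers.
\end{proof}

\subsection{Almost minimizing pairs and their regularity}

For $E\in\C$ put
\[
J_E(z)=f(z)+\eta\|z-\iota E\|^2 .
\]
This function is convex. Since $\eta$ is small, it is also increasing in $\mu$ on pairs of mass at most $\Lambda$. Hence $F\mapsto J_E(\iota F)$ is lower semicontinuous in $L^1$ on sets of energy at most $\Lambda$.

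\begin{definition}
A \emph{$\delta$-chain from $E$ in $U$} is a finite sequence $E=E_0,\dots,E_m$ such that
\[
E_i\triangle E\subset U,\qquad |E_i\triangle E_{i-1}|<\delta,\qquad J_E(\iota E_i)<f(E)+\delta .
\]
A pair $x$ is \emph{reducible} in $U$ if there is $\eps>0$ with the following property. For every $E$ with $\|\iota E-x\|<\eps$ and every $\delta>0$, some $\delta$-chain from $E$ in $U$ ends with $f(E_m)<f(E)-\eps$. Otherwise $x$ is \emph{almost minimizing} in $U$.
\end{definition}

The next proposition is Pitts' combinatorial argument \cite{Pit81}, carried out in the linear space $\mathbb H$.

\begin{proposition}\label{prop:pitts}
If $x$ is reducible in open sets $U_0,\dots,U_p$ with disjoint closures, then $x$ is trivial.
\end{proposition}

\begin{proof}
Let $c=f(x)$ and $\rho>0$. Choose $\eps$ valid for all the $U_i$, with $\eps+(p+1)\sqrt{2\eps/\eta}<\rho/4$. Choose a neighborhood $W\subset B_{\eps/2}(x)$ on which $f<c+\eps/2$.

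A class in $H_k(W,W\cap X^c)$, $k\le p$, is carried by a compact pair $(K,L)$ with $f\le c-\sigma$ on $L$ for some $\sigma>0$. For each $\delta>0$, it is represented by a map $\varphi$ from a finite $k$-dimensional simplicial pair into the $\delta$-neighborhoods of $(K,L)$. Below, $o(1)$ refers to $\delta\to0$.

Subdivide until the images of stars have diameter less than $\delta$, and then take one barycentric subdivision. Color each new vertex $e$ by the dimension $i(e)$ of the simplex of which it is the barycenter. Let $b_e$ be its barycentric coordinate, and put $t_e=\min\{1,(p+1)b_e\}$. At each point, at most one $t_e$ of each color is nonzero, and at least one $t_e$ equals $1$.

By (X3), choose $E_e$ with $\|\iota E_e-\varphi(e)\|<2\delta$. Take a reducing $\delta$-chain from $E_e$ in $U_{i(e)}$ and join its members by segments in $\mathbb H$. Stop when $f$ first reaches $f(E_e)-\eps$, and write the resulting path as $\iota E_e+v_e(t)$, $0\le t\le1$. Convexity of $J_{E_e}$ gives
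\begin{equation}\label{eq:path}
-\eps\le f(\iota E_e+v_e)-f(E_e)\le\delta-\eta\|v_e\|^2 .
\end{equation}
Define
\[
\varphi_t=\varphi+\sum_ev_e(t\,t_e).
\]
For small $\delta$, this homotopy stays in $B_{\rho/4}(x)$. The bound on $D^2g$ gives
\[
f(\varphi_t)-f(\varphi)\le\sum_e\Bigl(f(\iota E_e+v_e)-f(E_e)+\tfrac\eta4\|v_e\|^2\Bigr)+o(1).
\]
By \eqref{eq:path}, $f(\varphi_t)\le f(\varphi)+o(1)$ and $f(\varphi_1)\le f(\varphi)-\frac34\eps+o(1)$.

We claim that $\varphi_t$ stays within $o(1)$ of $X$. Take any sequence of parameters with $\delta\to0$. Along a subsequence, the values of $\varphi$ converge to some $z\in X$. The point $\iota E_e+v_e$ of color $i$ lies on a segment between sets at distance less than $\delta$. By (X1) and (X2), it subconverges to some $z_i\in X$, and $z_i-z$ is supported in $\overline U_i$. These supports are disjoint, so $z+\sum_i(z_i-z)\in X$ by locality. This proves the claim.

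Set $K'=X\cap\overline B_{\rho/2}(x)$ and $L'=K'\cap\{f\le c-\min(\sigma/2,\eps/8)\}$. The class vanishes in every neighborhood of $(K',L')$, hence in $H_k(K',L')$.
\end{proof}

\begin{proposition}\label{prop:reg}
If $x$ is almost minimizing in $U$, then it is layered and almost stable in $U$ for $(\Phi^x,h^x)$.
\end{proposition}

\begin{proof}
There are $E_j$ with $\iota E_j\to x$, and $0<\delta_j<1/j$, such that every endpoint $F$ of a $\delta_j$-chain from $E_j$ in $U$ satisfies $f(F)\ge f(E_j)-1/j$.

Minimize $J_{E_j}$ among these endpoints. An $L^1$ limit $F_j$ of a minimizing sequence is again an endpoint, by lower semicontinuity and one additional step. Since $J_{E_j}(\iota F_j)\le f(E_j)$, we have $\eta\|\iota F_j-\iota E_j\|^2\le1/j$. Thus $\iota F_j\to x$.

Any $F$ with $F\triangle F_j\subset U$, $|F\triangle F_j|<\delta_j$ and smaller $J_{E_j}$ would also be an endpoint. So Taylor expansion at $\iota F_j$ gives, for all $F$ satisfying the first two conditions,
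\begin{equation}\label{eq:min}
\A_j(F_j)\le\A_j(F)+2\eta\|\iota F-\iota F_j\|^2 .
\end{equation}
Here $\A_j(F)=DJ_{E_j}(\iota F_j)[\iota F]$ is the functional associated with data converging to $(\Phi^x,h^x)$.

For a modification in $B_\rho$, the norm in \eqref{eq:min} is at most $C(\mu_F(\overline B_\rho)+\mu_{F_j}(\overline B_\rho)+\rho^3)$. Comparing with $F_j\setminus B_\rho$ gives $\mu_{F_j}(B_\rho)\le C\rho^2$ for small $\rho$. It follows that $F_j$ minimizes the surface energy of $\A_j$ in small balls up to an error $C\rho^3$. The admissible radius may depend on $j$. By regularity of almost minimizers in dimension three \cite{ASS77,Bom82}, $\partial F_j\cap U$ is an embedded $C^{1,\alpha}$ surface.

Along a flow, the last term of \eqref{eq:min} is quadratic in time. Hence $\partial F_j$ solves the Euler--Lagrange equation of $\A_j$ and is regular. For a flow with normal speed $u$, the derivative of $\iota F$ has norm at most $C\int|u|$, because the anisotropic mean curvature is bounded. Therefore
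\[
Q_j(u)\ge-C\eta\Bigl(\int|u|\Bigr)^2\ge-C\eta\Lambda\int u^2\ge-\int u^2 .
\]
Now apply Lemma~\ref{lem:closed}.
\end{proof}

\begin{theorem}\label{thm:reg}
Every nontrivial point $x=(E,\mu)$ is $p$-critical for $(\Phi^x,h^x)$.
\end{theorem}

\begin{proof}
By Propositions~\ref{prop:pitts} and~\ref{prop:reg} and Lemma~\ref{lem:crit}, it suffices to exclude atoms.

Suppose $\mu$ has an atom, and choose coordinates centered there. Let $\phi_t$ be the flow of the inward position field, cut off between $B_\rho$ and $B_{2\rho}$. For small $\rho$ and $t$, it multiplies every energy element by at most $1-t$ in $B_\rho$, and by at most $1+Ct$ everywhere. The constant $C$ is independent of $\rho$.

So the factor is at most $1-t\theta$ for a continuous function $\theta$ supported in $B_{3\rho}$, with $|\theta|\le C$ and $\theta=1$ on $B_{\rho/2}$. Consequently
\[
T_t(F,\nu)=\bigl(\phi_tF,\ (\phi_t)_\#((1-t\theta)\nu)\bigr)
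\]
is a continuous deformation of $X$. The derivative $\partial_tf(T_tz)$ is continuous in $(z,t)$. At $(x,0)$ it is negative for small $\rho$, because the atom dominates all other terms. Thus $T_t$ pushes a small neighborhood of $x$ into $X^c$, decreasing $f$ and staying in any prescribed neighborhood. So $x$ is trivial.
\end{proof}

\subsection{Nondegenerate boundaries}

The following is a homological version of the local min--max theorems of White \cite{Whi94} and Marques--Neves \cite{MN21}.

\begin{proposition}\label{prop:cell}
Let $x=\iota E$ be a nondegenerate boundary of index $l$, and suppose $g=0$ near $x$. Then $x$ is an $l$-cell.
\end{proposition}

\begin{proof}
Put $c=\A(E)$. Extend orthonormal negative eigenfunctions $\varphi_1,\dots,\varphi_l$ of $Q$, and the unit normal $\nu$, smoothly to $M$. Let $\pi_i(F)=\int_F\varphi_i-\int_E\varphi_i$. For $t\in\mathbb R^l$, let $\phi_t$ be the time-one flow of $\sum t_i\varphi_i\nu$.

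\medskip\noindent\textbf{Step 1.} \emph{If $F$ is $L^1$-close to $E$ and $\pi(F)=0$, then $\A(F)\ge c$.}

We use the selection principle of \cite{CL12}. Suppose $F_j\to E$ are counterexamples, and put $d_j=|F_j\triangle E|$. Extending the Cahn--Hoffman field of $\partial E$ and integrating by parts gives $c\le\A(F)+\Lambda_0|F\triangle E|$ for all $F$. Let $G_j$ minimize
\[
\A(G)+K|\pi(G)|^2+2\Lambda_0(|G\triangle E|-d_j)_+ .
\]
The minimum is less than $c$, so $|G_j\triangle E|\le2d_j$. The $G_j$ are uniform almost minimizers. Their boundaries are therefore normal graphs $u_j\to0$ in $C^1$, and
\[
\A(G_j)+K|\pi(G_j)|^2=c+\tfrac12Q(u_j)+K\sum_i\Bigl(\int\varphi_iu_j\Bigr)^2+o(\|u_j\|_{H^1}^2).
\]
For $K$ large, nondegeneracy makes this at least $c$, a contradiction.

\medskip\noindent\textbf{Step 2.}
The sets $\{(F,\mu):|F\triangle E|<r,\ a<c+r\}$ form a neighborhood basis of $x$. By Vietoris--Begle, applied to their compact exhaustions, we may work instead with
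\[
N_r=\{F:|F\triangle E|<r,\ \A(F)<c+r\},\qquad N_r^-=N_r\cap\{\A<c\}.
\]
Homology is then taken with supports on which $\A$ stays uniformly below the stated bound. By Lemma~\ref{lem:contr}, $N_{r'}$ contracts inside $N_r$ for $r'\ll r$. It remains to identify the system $N_r^-$ with the sphere $S^{l-1}$. If $l=0$, then $N_r^-$ is empty by Step~1, so assume $l\ge1$.

As $r\to0$, the sets in $N_r$ converge strictly to $E$. By Reshetnyak's continuity theorem, $t\mapsto\A(\phi_tF)$ is then $C^2$-close to $t\mapsto\A(\phi_tE)$. In particular, it is strictly concave on a fixed ball.

By the implicit function theorem, there is a unique small $t(F)$ with $\pi(\phi_{t(F)}F)=0$, depending continuously on $F$. For $F\in N_r^-$, Step~1 gives $\A(\phi_{t(F)}F)\ge c>\A(F)$. Hence $t(F)\ne0$, and we put $\theta(F)=t(F)/|t(F)|$. By concavity, $s\mapsto\A(\phi_{-s\theta(F)}F)$ decreases for $s\ge0$ within that ball.

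For small $\rho$, define $j_\rho:S^{l-1}\to N_r^-$ by $j_\rho(\omega)=\phi_{-\rho\omega}E$. Then $\theta\circ j_\rho$ is the identity.

Fix $\rho$ and take $r'$ much smaller. Move $F\in N_{r'}^-$ to $\phi_{-\rho\theta(F)}F$ along the decreasing ray. Then, keeping this diffeomorphism fixed, contract $F$ to $E$ by Lemma~\ref{lem:contr}. During the second stage, the energy is at most $c-\kappa\rho^2+o(1)$ as $r'\to0$, for some $\kappa>0$. So the inclusion $N_{r'}^-\subset N_r^-$ is homotopic to $j_\rho\circ\theta$. The system $N_r^-$ therefore has the homology of $S^{l-1}$, and the exact sequence of the pair completes the proof.
\end{proof}

\subsection{Proofs of the main theorems}

By Vietoris--Begle, $X\cap\{a\le t\}$ has the same homology as $\{\A\le t\}\subset\C$. Thus $\beta_k(b)=\dim H_k(X\cap\{a<b\})$.

\begin{proof}[Proof of Theorem~\ref{thm:morse}]
Fix $k$ and take $p>k$. First let $h\in\mathcal G_\Phi$, and take $g=0$. By Theorem~\ref{thm:reg} and Proposition~\ref{prop:genh}, the nontrivial points below $b$ lie in a finite set of nondegenerate boundaries. This set contains every critical boundary of index at most $p$ and energy less than $b$. Propositions~\ref{prop:cell} and~\ref{prop:alg} give the result.

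Now let $h=0$ and let $\Phi$ be bumpy. The set $\mathcal S=\mathcal S(p,b)$ is finite by Proposition~\ref{prop:mult}(i). We may assume that $b\notin a(\mathcal S)$. Indeed, slightly decreasing $b$ changes neither the counts nor, by the proof of Proposition~\ref{prop:alg}, the homology in degrees at most $p-1$.

For each $x\in\mathcal S$ with a component of multiplicity at least two, choose a smooth bump function $\chi_x$ on $\mathbb H$, equal to one near $x$. Take the supports disjoint, contained in $\{a<b\}$, and free of other points of $\mathcal S$. Put
\[
g_\eps(F,\mu)=-\eps\sum_x\sigma_x\,\chi_x(F,\mu)\bigl(\Vol(F)-\tfrac12\Vol(M)\bigr),
\]
where volume is extended linearly to $\mathbb H$. For small $\eps$, the function $f=a+g_\eps$ is admissible and $\{f<b\}=\{a<b\}$.

We claim that for small $\eps$, no nontrivial point of $f$ lies in $\spt\chi_x$. Otherwise take such points $x_j$ with $\eps_j\downarrow0$. By Theorem~\ref{thm:reg} and Proposition~\ref{prop:cpt}, they subconverge to a point of $\mathcal S$, which must be $x$. Near $x$ the data are exactly $(\Phi,\sigma_x\eps_j)$. This contradicts Proposition~\ref{prop:mult}(ii).

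The remaining nontrivial points belong to $\mathcal S$ and have multiplicity one. They are nondegenerate boundaries, and $g_\eps$ vanishes near them. Propositions~\ref{prop:cell} and~\ref{prop:alg} apply as before.

Finally, complementation acts freely on $X$, and we can choose $g_\eps$ invariant under it. The quotient has the same local homology, so the same proof applies there.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:index}]
Let $c=\omega_p(\Phi)$, and work modulo complementation, with $p+1$ in place of $p$ above. Choose $\delta\in(0,1)$ so that $[c-\delta,c+\delta]$ contains no value of $a$ on $\mathcal S(p+1,c+1)$ other than $c$.

By Lemma~\ref{lem:width}, the class $\lambda^p$ pairs nontrivially with $H_p(\{a<c+\delta\})$ and trivially with $H_p(\{a<c-\delta\})$. Hence
\[
H_p(\{a<c+\delta\},\{a<c-\delta\})\ne0 .
\]
Choose the perturbation in the preceding proof so that it changes neither sublevel set. By \eqref{eq:crit}, there is a $p$-cell between these two levels. It is a nondegenerate boundary of index $p$, and its energy is $c$ by the choice of $\delta$.
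\end{proof}

\appendix
\section{Local contractions and the widths}

\begin{lemma}\label{lem:contr}
For every $E\in\C$ there is a continuous map $T:\C\times[0,1]\to\C$ with
\[
T(F,0)=F,\qquad T(F,1)=E,\qquad T(F,s)\triangle E\subset F\triangle E .
\]
Moreover, $\sup_s\F(T(F,s))\le\F(F)+o(1)$ as $F\to E$ in $L^1$.
\end{lemma}

\begin{proof}
Embed $M$ in a Euclidean space. By the theorems of Sard and Fubini, almost every height function $u$ is Morse and has nonzero tangential gradient almost everywhere on $\partial^*E$. All level sets of such a $u$ are $\mu_E$-null.

The sets $G_s=E\cap\{u<s\}$ increase from $\varnothing$ to $E$, and $s\mapsto\F(G_s)$ is continuous by continuity of BV traces. By \eqref{eq:sub},
\[
\F(F\cup G_s)\le\F(F)+\F(G_s)-\F(F\cap G_s).
\]
If $F_j\to E$ and $s_j\to s$, then $F_j\cap G_{s_j}\to G_s$. By lower semicontinuity, the right side is at most $\F(F)+o(1)$, uniformly in $s$. This deforms $F$ to $F\cup E$. The same construction applied to complements deforms $F\cup E$ to $E$.
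\end{proof}

Let $\mathcal Z$ be $\C$ modulo complementation, and let $\lambda\in H^1(\mathcal Z;\Z)$ be the class of this double cover. A \emph{$p$-sweepout} is a continuous map $\varphi$ from a finite complex to $\mathcal Z$, with no concentration of mass, such that $\varphi^*\lambda^p\ne0$. The width $\omega_p(\Phi)$ is the infimum of $\sup\F\circ\varphi$ over all $p$-sweepouts. It is finite by comparison with area.

\begin{lemma}\label{lem:width}
$\omega_p(\Phi)$ is the infimum of those $b$ for which $\lambda^p\ne0$ in the \v Cech cohomology of $\mathcal Z\cap\{\F\le b\}$.
\end{lemma}

\begin{proof}
A $p$-sweepout with values in this sublevel set shows that $\lambda^p\ne0$ there.

Conversely, suppose $\lambda^p\ne0$ on the sublevel set. Then it is nonzero on the $p$-skeleton of the nerve of every sufficiently fine finite cover. Send each vertex of the nerve to a point of the corresponding set of the cover, and extend over the skeleta inductively as follows.

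The boundary of a simplex has image of small diameter, so it lifts to $\C$. The compact set $\{\F\le b+1\}$ has finite covers by arbitrarily small balls on which Lemma~\ref{lem:contr} increases the energy by at most $\eps$. If the image has diameter below the Lebesgue number of such a cover, that lemma extends the map over the simplex with small diameter. Choosing these covers successively from dimension $p$ downward makes all $p$ steps possible.

The resulting map has energy at most $b+p\eps$ and induces the same double cover. Its values are built by unions and intersections from finitely many fixed sets and sublevel sets of finitely many Morse functions. Hence it has no concentration of mass, and it is a $p$-sweepout.
\end{proof}

\end{document}
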